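\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\uint}{u^{\mathrm{int}}}
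\newcommand{\uapp}{u^{\mathrm{app}}}

\title{Failure of Ekman's spin-down law for a rapidly rotating fluid at large Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes--Coriolis equations above a no-slip bottom, around a uniform geostrophic current, when the Rossby number and the isotropic viscosity vanish at the same rate. Ekman's theory predicts a damped two-dimensional Euler equation in the limit. Its known justifications require the boundary layer to be small or spectrally stable. We prove that the prediction is false in general. For every sufficiently large Reynolds number of the layer, we construct solutions which converge strongly in $L^\infty(0,T;L^2)$ to an analytic two-dimensional flow whose deviation from the uniform current grows exponentially instead of decaying. The limit obeys a different system, in which the velocity is coupled to the wave number of rolls living inside the layer. We also prove, with no numerical input, that the Ekman spiral is unstable and that these rolls bifurcate from it supercritically.
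\end{abstract}

\section{Introduction}

Our aim is to decide whether the law of Ekman friction, on which the asymptotic theory of rotating fluids rests, survives when the boundary layer has a large Reynolds number. We use the ocean model of Dalibard \cite{Dal} in the absence of wind: a homogeneous fluid fills $\Upsilon=\T^2\times(0,1)$, $\T=\R/2\pi\Z$, between a no-slip bottom and a rigid lid. Unlike in \cite{Dal}, the viscosity is the same in all directions, and the fluid carries a uniform geostrophic current $G$. In rescaled variables the equations are
\begin{equation}\label{NSC}
\begin{gathered}
\p_tu+u\cdot\nabla u+\frac1\e e_3\wedge(u-G)-\nu\Delta u+\nabla p=0,\qquad \dv u=0,\\
u_{|z=0}=0,\qquad \p_zu_{h|z=1}=0,\qquad u_{3|z=1}=0,
\end{gathered}
\end{equation}
with $u$ and $p$ periodic in $x_h=(x_1,x_2)$. The constant term is the mean pressure gradient which balances $G$. In the frame moving with $G$ it disappears, and the bottom slides at velocity $-G$. By reflection across $z=1$, solutions of \eqref{NSC} are also solutions between two no-slip plates.

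We take
\[
G=(\cos\alpha,\sin\alpha,0),\quad \alpha=\frac\pi3,\qquad \nu=\mu^2\e,\qquad \eta:=\sqrt{\e\nu}=\mu\e,
\]
and let $\e\to0$ with $\mu>0$ fixed. The Ekman layer has thickness $\eta$, and its Reynolds number is $|G|\eta/\nu=1/\mu$. All the flows constructed below are independent of $x_2$, and we write $x=x_1$.

\subsection{Known results on Ekman layers}

According to Ekman's theory, $u$ is close to a two-dimensional flow $\bar u(t,x_h)$, matched to the no-slip condition by a spiral in the variable $\zeta=z/\eta$. Identifying horizontal vectors with complex numbers, the spiral below the current $G$ is
\begin{equation}\label{spiral}
W(\zeta)=U(\zeta)+iV(\zeta)=e^{i\alpha}\big(1-e^{-\sqrt i\,\zeta}\big),\qquad \sqrt i=e^{i\pi/4}.
\end{equation}
The suction created by the layer damps the interior flow. If $\bar u$ has mean $G$, the predicted equation is
\[
\p_t\bar u+\bar u\cdot\nabla_h\bar u+\frac{\mu}{\sqrt2}(\bar u-G)+\nabla_h\bar p=0,\qquad \dv_h\bar u=0.
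\]
For $\bar u=G+g(t,x)e_2$, with $g$ of zero mean, it reduces to
\begin{equation}\label{Ekman}
\p_tg+G_1\p_xg+\frac\mu{\sqrt2}\,g=0,\qquad\text{so that}\qquad \|g(t)\|_{L^2}=e^{-\mu t/\sqrt2}\|g(0)\|_{L^2}.
\end{equation}

When the horizontal viscosity is kept of order one, Ekman's law has been proved for data of any size. This is due to Grenier and Masmoudi \cite{GM} for well-prepared data, to Masmoudi \cite{Mas2} and Chemin, Desjardins, Gallagher and Grenier \cite{CDGG} for general data, and to Dalibard \cite{Dal} under a random stationary wind. See \cite{GS} for a recent version with transport noise. It is enough that the horizontal viscosity be much larger than the vertical one \cite{Mas1}.

With an isotropic viscosity, the convergence theorems need a small Reynolds number \cite{GM,Mas2,CFG} or, following Rousset \cite{Rou} and Masmoudi and Rousset \cite{MR}, the spectral stability of the layer. These results are stated for $G=0$.

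Numerically, stability is lost near Reynolds number $55$ \cite{Lilly}. The nonlinear instability results of Desjardins and Grenier \cite{DG} and of Fischer and Saal \cite{FS} take the existence of an unstable mode as an input. The bifurcation analysis of Iooss, Nielsen and True \cite{INT} also relies on computed quantities. Moreover, an instability confined to the layer is invisible in $L^2$, and says nothing about the limit equation. To our knowledge, it has remained open whether the stability hypothesis is needed for the limit itself. We show that it is.

\subsection{The limit system}

We replace the spiral by a boundary layer which oscillates in $x$ at the scale $\eta$. Given a wave number $k>0$ and an outer velocity $G+ge_2$, we look for a frequency $\omega$ and for $(b,\varpi)(\theta,\zeta)$, $\theta\in\T$, $\zeta>0$, decaying as $\zeta\to\infty$, such that
\begin{equation}\label{cell}
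\begin{gathered}
-\omega\p_\theta b+(G+b)\cdot\nabla_kb+\mu e_3\wedge b-\mu\nabla_k\cdot\nabla_k b+\nabla_k\varpi=0,\\
\nabla_k\cdot b=0,\qquad b_{|\zeta=0}+G+ge_2=0,
\end{gathered}
\end{equation}
where $\nabla_k=(k\p_\theta,0,\p_\zeta)$. The \emph{Ekman transport} of $b$ is
\[
\fm[b]=\frac1{2\pi}\int_0^\infty\!\!\int_\T b_1\,d\theta\,d\zeta .
\]
The spiral is the $\theta$-independent solution, and its transport is $-(G_1+G_2+g)/\sqrt2$.

\begin{theorem}\label{thm:rolls}
There is $\mu_0>0$ such that, for $0<\mu<\mu_0$, there exists $k_*>0$ with the following properties. For every $k_\flat<k_*$ close enough to $k_*$:
\begin{enumerate}
\item The spiral \eqref{spiral} has an exponentially growing linear mode of wave number $k_\flat$.
\item Problem \eqref{cell} has exponentially decaying solutions $b=b_{k,g}$, $\omega=\Omega(k,g)$, with $\p_\theta b\ne0$, which depend analytically on $(k,g)$ near $(k_\flat,0)$.
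\item Setting $M(k,g)=\fm[b_{k,g}]$, one has at $(k_\flat,0)$
\begin{equation}\label{signs}
\p_k\Omega<G_1,\qquad \p_g\Omega<0,\qquad \p_kM>0.
\end{equation}
\end{enumerate}
\end{theorem}

Slow modulations of these rolls lead to the system
\begin{equation}\label{limit}
\p_tk+\p_x\big(\Omega(k,g)\big)=0,\qquad
\p_tg+G_1\p_xg=\mu\Big(M(k,g)-\frac1{2\pi}\int_\T M(k,g)\,dx\Big).
\end{equation}
The first equation is the conservation of the number of rolls. The second one gives the Coriolis force on the weak interior flow which compensates the transport in the layer. With the transport of the spiral in place of $M$, it is exactly \eqref{Ekman}.

\subsection{Convergence result}

\begin{theorem}\label{thm:main}
Let $0<\mu<\mu_0$. There exist $T,\sigma>0$, a real analytic solution $(k,g)$ of \eqref{limit} on $[0,T]\times\T$, where $g$ has zero mean and $g(0)\not\equiv0$, and initial data $u_0^\e$ with the following properties.
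\begin{enumerate}
\item The fields $u_0^\e$ are $C^2$, divergence free and uniformly bounded. They satisfy the boundary conditions, and $u^\e_0\to G+g(0)e_2$ in $L^2(\Upsilon)$.
\item If $u^\e$ is a Leray solution of \eqref{NSC} with datum $u^\e_0$, then
\[
\lim_{\e\to0}\ \sup_{0\le t\le T}\|u^\e(t)-G-g(t)e_2\|_{L^2(\Upsilon)}=0.
\]
\item For all $t\in[0,T]$,
\[
\|g(t)\|_{L^2(\T)}\ge e^{\sigma t}\|g(0)\|_{L^2(\T)}.
\]
\end{enumerate}
Moreover, $g(0)$ can be taken arbitrarily small in any $C^j$ norm.
\end{theorem}

Thus the solutions converge strongly, the limit is smooth and two-dimensional, and it does not solve the damped Euler equation. Comparing with \eqref{Ekman}, we see that even the sign of the predicted effect is wrong: the boundary layer spins the large-scale jets up.

\begin{remark}
A large Reynolds number is necessary for this growth. The steady solution
\[
u_E=e^{i\alpha}\Big(1-\frac{\cosh(\sqrt i(1-z)/\eta)}{\cosh(\sqrt i/\eta)}\Big)
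\]
satisfies $z^2|\p_zu_E|\le C\eta$. As in \cite{GM}, Hardy's inequality shows that $\|u(t)-u_E\|_{L^2}\le\|u(0)-u_E\|_{L^2}$ as soon as $\mu\geq 4C$.
\end{remark}

\begin{remark}
The data are specially prepared inside the layer, where they depend on $\e$, and $T$ is small. We make no claim about generic data. The current $G$ keeps the outer velocity away from zero, so that the rolls cover the whole bottom. The case $G=0$ is not treated here.
\end{remark}

\subsection{Strategy of proof}

Section \ref{sec:BL} proves Theorem \ref{thm:rolls}. We start from the inviscid neutral mode carried by an inflection point of $U$, a classical mechanism (see \cite{GSW,Lin}), and follow it to small viscosity. The main difficulty is the cubic, or Landau, coefficient of the bifurcation. For shear flows it is usually obtained formally \cite{Hue} or numerically \cite{BDG}; see \cite{LWZ} for a rigorous bifurcation theorem for Poiseuille flow. Here rotation helps. The rolls mix the velocity $V$ across the critical layer, and the Coriolis force turns the resulting jump of $V$ into a jump of $U''$. This produces an explicit term of size $\mu^{-1}\log(1/\mu)$, while all the other terms are $O(\mu^{-1})$.

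Section \ref{sec:int} couples the rolls to the interior. Modulation equations for dissipative wave trains go back to \cite{HK}, and were justified for a Ginzburg--Landau system in analytic classes in \cite{HRS}. A coupling between Ekman rolls and a mean flow was derived formally, near the onset of instability, in \cite{HL}.

We do not know whether the rolls are stable, so errors may grow like $e^{Ct/\eta}$. In Section \ref{sec:CV} we therefore build an approximate solution with an error $e^{-c/\eta}$. We expand in powers of an almost fastest growing mode, as in Grenier's method \cite{Gre}, but this mode is one of the limit system \eqref{limit}. The expansion is stopped at an order proportional to $1/\eta$, as in Neishtadt's averaging theorem \cite{Nei}.

\section{Construction of travelling boundary layers}\label{sec:BL}

In this section $\|\cdot\|$ is the norm of $L^2(\R_+)$, and $\pr{f,h}=\int_0^\infty fh$ is \emph{bilinear}. Limits are taken as $\mu\to0$. Implicit constants do not depend on $\mu$, nor on the parameters $\kappa,c$ below.

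\subsection{The inviscid neutral mode}

Linearize the equations around the spiral, and consider a perturbation $(\phi',v,-i\kappa\phi)e^{i\kappa(x-ct)/\eta}$. Taking the curl in the $(x,z)$ plane and dividing by $i\kappa$, we obtain the operator
\begin{equation}\label{L}
L(\phi,v)=\big(\cA q-U''\phi+i\delta^3v',\ \ \cA v-V'\phi-i\delta^3\phi'\big),\qquad q=\Delta_\kappa\phi,
\end{equation}
acting on $\phi\in H^4\cap H^2_0$ and $v\in H^2\cap H^1_0$, where
\[
\Delta_\kappa=\p_\zeta^2-\kappa^2,\qquad \delta=(\mu/\kappa)^{1/3},\qquad \cA=U-c+i\delta^3\Delta_\kappa .
\]

At the point $\zeta=\sqrt2\,s$ we have
\[
U=\cos\alpha-e^{-s}\cos(\alpha-s),\qquad W'=e^{-s}e^{i(\alpha+\pi/4-s)},\qquad U''=e^{-s}\sin(\alpha-s).
\]
Set $\zeta_0=\sqrt2\alpha$ and $c_0=U(\zeta_0)=\cos\alpha-e^{-\alpha}\in(0,G_1)$. Starting from $U(0)=0$, the function $U$ decreases until $s=\alpha-\pi/4$, and then increases until $s=\alpha+3\pi/4$. For $s>\alpha$ one has $U\ge\cos\alpha-e^{-s}>c_0$. Hence, for real $c$ close to $c_0$, the function $U-c$ has a single zero $\zeta_c$, and $|U-c|\gtrsim\min(|\zeta-\zeta_c|,1)$. The function $K=-U''/(U-c_0)$ is smooth and decays exponentially, and
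\begin{equation}\label{values}
U'(\zeta_0)=V'(\zeta_0)>0,\qquad K(\zeta_0)=1 .
\end{equation}

\begin{lemma}
The Dirichlet operator $-\p_\zeta^2-K$ on $\R_+$ has a simple lowest eigenvalue $-k_0^2$, with $k_0>0$, and a corresponding eigenfunction $\phi_0>0$ with $\|\phi_0\|=1$.
\end{lemma}

\begin{proof}
The essential spectrum is $[0,\infty)$, so it suffices to show that $Q(f)=\int f'^2-Kf^2$ takes a negative value. Let $f_R=(U-c_0)_+\chi(\cdot/R)$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. Since $(\p_\zeta^2+K)(U-c_0)=0$, we have $Q(f_R)=O(1/R)$. Fix $h\in C_c^\infty(0,\infty)$ with $h(\zeta_0)=1$. For large $R$,
\[
Q(f_R+th)=Q(f_R)-2tU'(\zeta_0)+t^2Q(h).
\]
This is negative if $t>0$ is small and $R$ is then large enough.
\end{proof}

\subsection{The critical layer and the wall layer}

Let $\kappa\ge k_0/2$, let $c$ be real and close to $c_0$, and let $\mu$ be small. Put
\[
\varrho=|U-c|+\delta,\qquad \|f\|_\kappa^2=\|f'\|^2+\kappa^2\|f\|^2,
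\]
and denote by $\|\cdot\|_\kappa^*$ the dual norm on $H^{-1}$. By the Lax--Milgram lemma, $\cA:H^1_0\to H^{-1}$ is invertible. Its inverse $\cA^{-1}$ is symmetric for $\pr{\cdot,\cdot}$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:airy}
{\rm(a)} One has
\[
\|\varrho\cA^{-1}f\|+\delta^2\|\cA^{-1}f\|_\kappa\lesssim\|f\|,\qquad
\|\cA^{-1}f\|\lesssim\min\big(\|f/\varrho\|,\ \delta^{-2}\|f\|^*_\kappa\big).
\]
In particular $\|\cA^{-1}f\|\lesssim\delta^{-1/2}\|f\|_{H^1}$.

{\rm(b)} Let also $\kappa\le3k_0$. There is a function $\Sigma$, supported in a fixed compact subset of $(0,\infty)$, such that, with $B(\zeta)=\int_0^\zeta\Im\Sigma$,
\begin{equation}\label{Sigma}
|\Sigma|\lesssim\frac1\varrho,\qquad \|\Im\Sigma\|_{L^1}\lesssim1,\qquad \int\Sigma^2=O(1),\qquad
\int\Sigma B=\frac{\pi\log(1/\delta)}{U'(\zeta_c)^2}+O(1).
\end{equation}
For all $f,h$ in the unit ball of $H^1(\R_+)$,
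\begin{equation}\label{LAP}
\|\cA^{-1}f-f(\zeta_c)\Sigma\|\lesssim1,\qquad |\pr{\cA^{-1}f,h}|\lesssim1,\qquad \|\cA^{-1}f\|_\kappa\lesssim\delta^{-3/2}.
\end{equation}
For fixed real $f,h\in H^1$, as $\mu\to0$ and $c\to c_0$,
\begin{equation}\label{Plemelj}
\Im\pr{\cA^{-1}f,h}\longrightarrow\pi f(\zeta_0)h(\zeta_0)/U'(\zeta_0).
\end{equation}
\end{lemma}

The condition $\phi'(0)=0$ is handled by a wall layer. Assume that $\kappa\le\mu^{-1/2}$. Let $\tilde c=c+i\mu\kappa$, and define $\gamma$ by $i\delta^3\gamma^2=\tilde c$ and $\Re\gamma>0$. Then $|\gamma|\simeq\delta^{-3/2}\gg\kappa$ and $\arg\gamma\to-\pi/4$. In the variable $Y=\gamma\zeta$ we have $\cA=U+\tilde c(\p_Y^2-1)$. Since $(\p_Y^2-1)\big((Y^2+Y)e^{-Y}\big)=-4Ye^{-Y}$, the function
\[
q^0=\Big(\gamma+\frac{U'(0)}{4\tilde c}(Y^2+Y)\Big)e^{-Y}
\]
satisfies $\|\cA q^0\|\lesssim|\gamma|^{-3/2}\simeq\delta^{9/4}$. Moreover $\pr{q^0,e^{-\kappa\zeta}}\to1$. We subtract $\cA^{-1}(\cA q^0)$ and multiply by a constant close to $1$. This gives a function $q_w$ which spans the kernel of $\cA$ in $H^2$, with
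\begin{equation}\label{wall}
\begin{gathered}
\pr{q_w,e^{-\kappa\zeta}}=1,\qquad q_w=q^\sharp+q^\flat,\qquad q^\sharp=(1+o(1))q^0,\\
|q^\sharp|+\zeta|(q^\sharp)'|\lesssim|\gamma|e^{-|\gamma|\zeta/2},\qquad \|q^\flat\|+\delta\|(q^\flat)'\|\lesssim\delta^{5/4}.
\end{gathered}
\end{equation}
By Hardy's inequality $\|q_w\|_\kappa^*\lesssim\delta^{3/4}$. Since $|\phi_0|\lesssim\zeta$, we also have $|\pr{q_w,\phi_0}|\lesssim\delta^{5/4}$.

We can now reduce $L$ to a second order operator. For $\phi\in H^1_0$, set
\[
v[\phi]=\cA^{-1}(V'\phi+i\delta^3\phi'),\qquad r[\phi]=\cA^{-1}\big(U''\phi-i\delta^3v[\phi]'\big),
\]
and let $\Pi r=r-\pr{r,e^{-\kappa\zeta}}q_w$. For $\phi\in H^2\cap H^1_0$ one has $\phi'(0)=-\pr{\Delta_\kappa\phi,e^{-\kappa\zeta}}$. Therefore, for $f_1,f_2\in L^2$, the equation $L(\phi,v)=(f_1,f_2)$ is equivalent to $\phi\in H^1_0$ and
\begin{equation}\label{reduced}
v=v[\phi]+\cA^{-1}f_2,\qquad
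\cP\phi:=\Delta_\kappa\phi-\Pi r[\phi]=\Pi\cA^{-1}\big(f_1-i\delta^3(\cA^{-1}f_2)'\big).
\end{equation}
Writing $U''=-K(U-c)-K(c-c_0)$, we find
\begin{gather}
r[\phi]=-K\phi-(c-c_0)\cA^{-1}(K\phi)+r_1[\phi],\qquad r_1[\phi]=i\delta^3\cA^{-1}\big(\Delta_\kappa(K\phi)-v[\phi]'\big),\label{r}\\
\cP\phi=(\Delta_\kappa+K)\phi+(c-c_0)\cA^{-1}(K\phi)-r_1[\phi]+\pr{r[\phi],e^{-\kappa\zeta}}q_w.\label{P}
\end{gather}
If $\|\phi\|_\kappa\le1$, Lemma \ref{lem:airy} gives
\begin{equation}\label{rbounds}
\|v[\phi]\|+\|\cA^{-1}(K\phi)\|\lesssim\delta^{-1/2},\qquad\|r_1[\phi]\|\lesssim\delta^{1/2},\qquad
\|r_1[\phi]\|_\kappa^*\lesssim\delta\ \text{ if }\kappa\le3k_0 .
\end{equation}
For the last bound, move $\cA^{-1}$ onto the test function and use the third estimate in \eqref{LAP}.

\subsection{The viscous neutral mode}

\begin{proposition}\label{prop:neutral}
For small $\mu$, there are real numbers $(k_*,c_*)=(k_0,c_0)+O(\mu^{1/3})$ such that the following holds with $c=c_*$.

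{\rm(i)} For $\kappa=k_*$, the kernel of $L$ is spanned by one pair $(\phi_1,v_1)$, with $\pr{\phi_1,\phi_0}=1$ and $\phi_1\to\phi_0$ in $H^1$. There is $\phi^*\to\phi_0$ in $H^1$ such that the range of $L$ is annihilated by
\[
\ell(f_1,f_2)=\pr{q^*,f_1}+\pr{v^*,f_2},\qquad q^*=\cA^{-1}\phi^*,\qquad v^*=i\delta^3\cA^{-1}\big((q^*)'\big).
\]

{\rm(ii)} The operator $L$ is injective for every $\kappa\ge3k_0/2$. If $\kappa=2k_*$ and $L(\phi,v)=(f_1,f_2)$, then
\begin{equation}\label{second}
\|\phi\|_{W^{1,\infty}}+\|\min(\zeta,1)q\|+\delta^{3/4}\|q\|+\delta\|v\|\lesssim\|f_1/\varrho\|+\|f_2\| .
\end{equation}
\end{proposition}

\begin{proof}
(i) Consider the rectangle $|c-c_0|\le C_0\mu^{1/3}$, $|\kappa-k_0|\le C_0^2\mu^{1/3}$. We take $\mu$ small depending on $C_0$, so that the constants below are independent of $C_0$. Write $\cP=\p_\zeta^2+K-k_0^2+E$. By \eqref{LAP}, \eqref{P} and \eqref{rbounds}, the norm of $E:H^1_0\to H^{-1}$ is $O(\delta^{3/4})$.

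The unperturbed operator is symmetric and Fredholm, with kernel $\C\phi_0$. Hence there is a unique pair $(\phi,d)\in H^1_0\times\C$ such that $\cP\phi=d\phi_0$ and $\pr{\phi,\phi_0}=1$. It depends continuously on $(\kappa,c)$, and $\phi=\phi_0+O(\delta^{3/4})$. Consequently
\[
d=\pr{E\phi_0,\phi_0}+O(\delta^{3/2})=k_0^2-\kappa^2+(c-c_0)J+O(\delta),\qquad J=\pr{\cA^{-1}(K\phi_0),\phi_0}.
\]
By Lemma \ref{lem:airy}(b) and \eqref{values}, $J$ is bounded and
\begin{equation}\label{J}
\Im J\longrightarrow J_0:=\pi\phi_0(\zeta_0)^2/U'(\zeta_0)>0 .
\end{equation}
Fix $C_0$ large. Then $\Im d$ has the sign of $c-c_0$ on two opposite sides of the rectangle, and $\Re d$ has the sign of $k_0-\kappa$ on the other two. By the Poincar\'e--Miranda theorem, $d$ has a zero $(k_*,c_*)$. At this point the kernel of $\cP$ is spanned by $\phi_1:=\phi$.

Since $\cP$ has index zero, the kernel of its transpose is also a line. By the same perturbation argument it is spanned by some $\psi=\phi_0+O(\delta^{3/4})$ in $H^1_0$. Pairing \eqref{reduced} with $\psi$ gives the functional $\ell$, with $\phi^*=\psi-\pr{\psi,q_w}e^{-\kappa\zeta}$.

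(ii) If $(\phi,v)$ is in the kernel, the energy identity for $b=(\phi',v,-i\kappa\phi)$ gives $\mu\kappa^2\|b\|^2\le\|W'\|_\infty\|b\|^2=\|b\|^2$. This settles the case $\kappa>\mu^{-1/2}$.

Now let $3k_0/2\le\kappa\le\mu^{-1/2}$, so that $\mu^{1/2}\le\delta\lesssim\mu^{1/3}$. The form $\|\phi\|_\kappa^2-\int K|\phi|^2$ is bounded below both by $(\kappa^2-k_0^2)\|\phi\|^2$ and by $\|\phi\|_\kappa^2-C\|\phi\|^2$. It is thus uniformly coercive for $\|\cdot\|_\kappa$. By \eqref{rbounds}, the last three terms of \eqref{P} have norm $O(\mu^{1/3}\delta^{-1/2}+\delta^{1/2})=O(\mu^{1/12})$ from $\|\cdot\|_\kappa$ to $\|\cdot\|^*_\kappa$. Hence $\cP$ is uniformly invertible.

Finally let $\kappa=2k_*$, and call $R$ the right-hand side of \eqref{second}. By Lemma \ref{lem:airy}(a), the function to which $\Pi$ is applied on the right of \eqref{reduced} is $O(R)$ in $L^2$. Thus $\|\phi\|_\kappa\lesssim R$ and $\|v\|\lesssim R/\delta$. Moreover $q$ is the sum of a function which is $O(R)$ in $L^2$ and of $O(R)q^\sharp$. The bounds on $q$ follow from \eqref{wall}. Since $q$ is $O(R)$ in $L^1+L^2$, the Green function of $\Delta_\kappa$ gives the bound on $\phi$.
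\end{proof}

From now on $\cA$, $\delta$, $\varrho$ and $\Sigma$ refer to $(\kappa,c)=(k_*,c_*)$. By \eqref{r}, the function $q_1=\Delta_\kappa\phi_1$ can be written
\begin{equation}\label{q1}
q_1=-K\phi_1+\tilde r-\beta q^\sharp,\qquad \tilde r=-(c-c_0)\cA^{-1}(K\phi_1)+r_1[\phi_1]-\beta q^\flat,\qquad\beta=O(1).
\end{equation}
Lemma \ref{lem:airy}, \eqref{wall} and \eqref{rbounds} yield, line after line,
\begin{equation}\label{sizes}
\begin{gathered}
\|\phi_1\|_{W^{1,\infty}}+\|\min(\zeta,1)q_1\|+\delta^{3/4}\|q_1\|\lesssim1,\\
\|v_1\|+\delta\|v_1'\|+\|q^*\|+\delta\|(q^*)'\|\lesssim\delta^{-1/2},\qquad\|\varrho q^*\|\lesssim1,\\
\|\tilde r\|+\delta\|\tilde r'\|+\|v^*\|+\delta\|(v^*)'\|\lesssim\delta^{1/2},\qquad\|\varrho v^*\|\lesssim\delta^{3/2}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:mult}
If $h$ stays bounded in $W^{1,\infty}$, then $\ell(hq_1,hv_1)=-\pr{\cA^{-1}\phi_0,hK\phi_0}+o(1)$.
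\end{lemma}

\begin{proof}
By \eqref{LAP}, the term $-K\phi_1$ in \eqref{q1} gives the main contribution. We show that the others tend to zero.

Up to an error $O(e^{-|\gamma|\zeta/2})$, the function $hq^\sharp$ is a bounded multiple of $\gamma e^{-Y}$, and hence of $\cA(\gamma Ye^{-Y})$. The error contributes $o(1)$, because $\|\varrho q^*\|\lesssim1$. Moreover $\pr{q^*,\cA(\gamma Ye^{-Y})}=\pr{\phi^*,\gamma Ye^{-Y}}\to0$, since $\phi^*\to\phi_0$ uniformly and $\phi_0(0)=0$.

In $\pr{q^*,h\tilde r}+\pr{v^*,hv_1}$ we may replace $h$ by the constant $h(\zeta_c)$, by \eqref{sizes} and $|h-h(\zeta_c)|\lesssim\varrho$. Next,
\[
\pr{q^*,\tilde r}+\pr{v^*,v_1}=-(c-c_0)\pr{q^*,\cA^{-1}(K\phi_1)}-i\,\mathcal E(q^*,v_1)+O(\delta^{1/2}),
\]
where $\mathcal E(f_1,f_2)=\delta^3\big(\pr{f_1,\cA^{-1}(f_2')}-\pr{\cA^{-1}(f_1'),f_2}\big)$. This form is antisymmetric, and $|\mathcal E(f_1,f_2)|\lesssim\delta\|f_1\|\|f_2\|$. Each of $q^*$, $v_1$ and $\cA^{-1}(K\phi_1)$ is a bounded multiple of $\Sigma$ plus a function bounded in $L^2$. Since $\|\Sigma\|\lesssim\delta^{-1/2}$, $\int\Sigma^2=O(1)$ and $\mathcal E(\Sigma,\Sigma)=0$, the right-hand side is $O(\delta^{1/2})$.
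\end{proof}

\subsection{The bifurcation equation}

Let $H^j_a=e^{-a\zeta}H^j(\T\times\R_+)$, and set
\begin{align*}
\cX&=\{(b,\varpi)\in (H^5_a)^3\times H^4_a:\ b_{|\zeta=0}\text{ is a constant horizontal vector}\},\\
\cY&=(H^3_a)^3\times\{f\in H^4_a:\ \textstyle\iint f=0\}\times\R^2 .
\end{align*}
The three left-hand sides of \eqref{cell} define a polynomial map $\Phi(b,\varpi,\omega;k,g)$ with values in $\cY$.

For fixed $\mu$ and small $a>0$, the differential of $\Phi$ in $(b,\varpi)$ at the spiral, with $(k,\omega,g)=(k_*,k_*c_*,0)$, is Fredholm of index zero. Indeed, it commutes with translations in $\theta$, and we can treat two cases separately.
\begin{itemize}
\item On functions independent of $\theta$ it is an isomorphism. The divergence gives $b_3$ and the vertical equation gives $\varpi$, both by integration from $+\infty$. The zero integral condition in $\cY$ is equivalent to $b_3(0)=0$. Then $b_1+ib_2$ solves a Dirichlet problem for $\p_\zeta^2-i$.
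\item On functions with zero mean in $\theta$, the terms containing $W-G$ or $W'$ are compact. What remains is the Dirichlet Stokes system with additional skew-symmetric terms with constant coefficients. For $a=0$ it is invertible, by Poincar\'e's inequality in $\theta$, the Lax--Milgram lemma and Stokes regularity. It is therefore invertible for small $a$.
\end{itemize}

Define $\fa(b)=\pr{\phi,\phi_0}$, where $-ik\phi$ is the coefficient of $e^{i\theta}$ in $b_3$. Fix $f_0\in C_c^\infty(0,\infty)$ with $\pr{q^*,f_0}=-1$. For real $s$, consider the problem
\begin{equation}\label{bordered}
\Phi(b,\varpi,kc;k,g)=\big(2\Re(d f_0e^{i\theta})\,e_3,\ 0,\ 0\big),\qquad\fa(b)=s,
\end{equation}
with unknown $(b,\varpi,d)\in\cX\times\C$. In the formulation \eqref{L}, the added force is $d(-f_0,0)$, on which $\ell$ takes the value $d$. The linearization of \eqref{bordered} has index zero, and it is injective by Proposition \ref{prop:neutral}. Thus \eqref{bordered} has a locally unique solution, analytic in $(k,c,g,s)$ near $(k_*,c_*,0,0)$. For $s=0$ it is the spiral.

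The shift $\theta\mapsto\theta+\pi$ changes $(s,d)$ into $(-s,-d)$. Hence, with $m=s^2$,
\begin{equation}\label{Fdef}
d=s\,F(k,c,g,m),\qquad \fm[b]=-\frac{G_1+G_2+g}{\sqrt2}+m\,H(k,c,g,m),
\end{equation}
where $F$ and $H$ are analytic, and $F$ is complex valued. The rolls correspond to $F=0$ and $m>0$.

We compute the first derivatives of $F$ at $(k_*,c_*,0,0)$ by expanding in $s$ and applying $\ell$. At order $s$ we obtain $F=0$ and
\begin{equation}\label{Flin}
F_k=\ell\big((\p_\kappa L)(\phi_1,v_1)\big),\quad F_c=-\ell(q_1,v_1),\quad
F_g=\ell(\dot Uq_1-\dot U''\phi_1,\ \dot Uv_1-\dot V'\phi_1).
\end{equation}
Here $\dot U+i\dot V=i(1-e^{-\sqrt i\zeta})$ is the derivative of the spiral with respect to $g$.

The transport of $fe^{in'\theta}$ by the stream function $\phi e^{in\theta}$ is $ik(n'\phi'f-n\phi f')e^{i(n+n')\theta}$. At order $s^2$ there appear a second harmonic $(\phi_2,v_2)$ and a mean flow $\mu^{-1}\widetilde W$, with $\widetilde W=\widetilde U+i\widetilde V$. Writing $X_j=(q_j,v_j)$, they solve
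\begin{gather}
L_{|\kappa=2k_*}(\phi_2,v_2)=-\tfrac12(\phi_1'X_1-\phi_1X_1'),\label{harm}\\
\widetilde W''-i\widetilde W=\tau',\qquad\widetilde W(0)=0.\label{mean}
\end{gather}
The Reynolds stress $\tau=\tau_1+i\tau_2$ is given by
\[
\tau_1=-2k_*\Im(\phi_1'\bar\phi_1),\qquad\tau_2=-2k_*\Im(v_1\bar\phi_1).
\]
In particular $H=\mu^{-1}\int\widetilde U$. Finally, the first harmonic at order $s^3$ gives
\begin{equation}\label{Fm}
F_m=\frac1\mu\,\ell\big(\widetilde Uq_1-\widetilde U''\phi_1,\ \widetilde Uv_1-\widetilde V'\phi_1\big)
+\ell\big(2\bar\phi_1'X_2+\bar\phi_1X_2'-\phi_2'\bar X_1-2\phi_2\bar X_1'\big).
\end{equation}

\subsection{Computation of the coefficients}

\begin{proposition}\label{prop:coef}
At the point $(k_*,c_*,0,0)$, the numbers $F_c$ and $F_g$ remain bounded as $\mu\to0$, and
\begin{gather*}
F_k\to-2k_0,\qquad\Im F_c\to J_0,\qquad\Im F_g\to J_0e^{-\alpha}(\sin\alpha-\cos\alpha),\\
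\frac{\mu F_m}{\log(1/\delta)}\to-2k_0J_0\phi_0(\zeta_0)^2,\qquad
\mu H\to-2\pi k_0\phi_0(\zeta_0)^2e^{-\alpha}\cos\Big(\alpha-\frac\pi4\Big).
\end{gather*}
\end{proposition}

\begin{proof}
\emph{$\bullet$ First step. The linear coefficients.} By Lemma \ref{lem:mult} and $\|v^*\|\to0$,
\[
F_c=J+o(1),\qquad F_g=-\pr{\cA^{-1}\phi_0,(K\dot U+\dot U'')\phi_0}+o(1).
\]
We have $\dot U(\zeta_0)=-e^{-\alpha}\sin\alpha$ and $\dot U''(\zeta_0)=e^{-\alpha}\cos\alpha$. The claims on $F_c$ and $F_g$ follow from \eqref{LAP} and \eqref{Plemelj}.

Using $L(\phi_1,v_1)=0$ to rewrite the derivative of the factor $\mu/\kappa$, we get
\[
(\p_\kappa L)(\phi_1,v_1)=-2\kappa(\cA\phi_1,0)-2i\mu X_1+\frac1\kappa\Big((U-c)X_1-(U''\phi_1,V'\phi_1)\Big).
\]
By Lemma \ref{lem:mult} and $U''=-K(U-c_0)$, the value of $\ell$ on the last two terms is $o(1)$. On the first one it is $-2\kappa\pr{\phi^*,\phi_1}\to-2k_0$.

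\smallskip
\emph{$\bullet$ Second step. The second harmonic.} By \eqref{wall}, \eqref{q1} and \eqref{sizes}, the right-hand side $(f_1,f_2)$ of \eqref{harm} satisfies $\|f_1/\varrho\|+\|f_2\|\lesssim\delta^{-3/2}$. For the wall part we used $|\phi_1|\lesssim\zeta$. Hence \eqref{second} gives
\[
\|\phi_2\|_{W^{1,\infty}}+\|\min(\zeta,1)q_2\|\lesssim\delta^{-3/2},\qquad\|q_2\|\lesssim\delta^{-9/4},\qquad\|v_2\|\lesssim\delta^{-5/2}.
\]
Set $X^*=(q^*,v^*)$. After an integration by parts, the second term of \eqref{Fm} becomes
\[
\pr{X^*,\ \bar\phi_1'X_2+\phi_2'\bar X_1}+\pr{(X^*)',\ 2\phi_2\bar X_1-\bar\phi_1X_2}.
\]
Recall that $\phi_1(0)=\phi_2(0)=0$. By \eqref{sizes}, the first components contribute at most a constant times $\delta^{-1/2}\delta^{-9/4}+\delta^{-3/2}\delta^{-3/2}$. The second components contribute $O(\delta^{-1/2}\delta^{-5/2})$. This term is thus $O(\delta^{-3})=O(1/\mu)$.

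\smallskip
\emph{$\bullet$ Third step. The mean flow.} The function $\tau_1$ is bounded in $L^2$. By \eqref{LAP} and Hardy's inequality,
\[
\tau_2=-\Gamma\Im\Sigma+O_{L^2}(1),\qquad\Gamma:=2k_*V'(\zeta_c)|\phi_1(\zeta_c)|^2 .
\]
Thus $\tau$ is bounded in $L^1+L^2$. The Green function of \eqref{mean} is $(e^{-\sqrt i(\zeta+\zeta')}-e^{-\sqrt i|\zeta-\zeta'|})/(2\sqrt i)$. It follows that $\widetilde W$ is bounded in $L^2\cap L^\infty$, and that $\widetilde W'-\tau$ is bounded in $L^2$. Therefore $\widetilde U$ is bounded in $H^1_0$, the function $(\widetilde V+\Gamma B)\phi_1$ is bounded in $H^1$, and $\|\widetilde V'\|\lesssim\delta^{-1/2}$. Moreover, since $K$ is real,
\[
\widetilde U''=-\widetilde V+\tau_1',\qquad\tau_1'=-2k_*\Im\big((\tilde r-\beta q^\sharp)\bar\phi_1\big).
\]

We insert this in the first term of \eqref{Fm}, without its factor $1/\mu$. By \eqref{sizes}, the pairing with $v^*$ is $O(1)$, and so are the terms containing $\tilde r$. The terms containing $q^\sharp$ are bounded by $C\|\varrho q^*\|\,\|\zeta^{1/2}q^\sharp/\varrho\|\lesssim1$, because $|\widetilde U|+|\phi_1|\lesssim\zeta^{1/2}$. By \eqref{LAP}, both $\pr{q^*,\widetilde UK\phi_1}$ and $\pr{q^*,(\widetilde V+\Gamma B)\phi_1}$ are bounded. Together with the second step, this leaves
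\[
\mu F_m=-\Gamma\pr{q^*,B\phi_1}+O(1)=-\Gamma\phi^*(\zeta_c)\phi_1(\zeta_c)\int\Sigma B+O(1).
\]
The limit of $\mu F_m/\log(1/\delta)$ now follows from \eqref{Sigma} and \eqref{values}.

\smallskip
\emph{$\bullet$ Fourth step. The transport.} Integrating \eqref{mean} against $1$ and against $e^{-\sqrt i\zeta}$, we find
\[
\int\widetilde W=i\widetilde W'(0)=-i\sqrt i\int\tau e^{-\sqrt i\zeta}.
\]
Since $\phi_0$ is real, $\tau_1\to0$ in $L^1$. By \eqref{LAP}, \eqref{Plemelj} and \eqref{values}, we have $\int\tau_2h\to-2\pi k_0\phi_0(\zeta_0)^2h(\zeta_0)$ for every $h\in H^1$. Hence $\int\widetilde W\to-2\pi k_0\phi_0(\zeta_0)^2\sqrt i\,e^{-\alpha(1+i)}$, and we take the real part.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rolls}}

The function $F(k,c,0,0)$ is defined by a linear problem on the first harmonic, which is holomorphic in $c$. Its complex zero $c(k)$ is a phase speed of the linearized equations. By Proposition \ref{prop:coef}, $\Im c'(k_*)=-\Im(F_k/F_c)<0$. Thus $\Im c(k)>0$ for $k$ slightly less than $k_*$, which is the first claim.

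By the same proposition, $F_c$ and $\mu F_m/\log(1/\delta)$ form a basis of $\C$ over $\R$, uniformly as $\mu\to0$. The second vector has a real negative limit. So $F=0$ can be solved for real analytic functions $c(k,g)$ and $m(k,g)$. Differentiating the equation, we obtain at $(k_*,0)$
\[
\p_kc\to0,\qquad \p_gc\to e^{-\alpha}(\cos\alpha-\sin\alpha)<0,\qquad\p_km<0 .
\]
Let $\Omega=kc$, and let $M$ be given by \eqref{Fdef}. For small $\mu$ we have at $(k_*,0)$
\[
\p_k\Omega=c_0+o(1)<G_1,\qquad\p_g\Omega<0,\qquad\p_kM=H\,\p_km>0 .
\]
Fix such a $\mu$. If $k_\flat<k_*$ is close to $k_*$, these inequalities persist at $(k_\flat,0)$, and $m(k_\flat,0)>0$. Taking $s=\sqrt{m(k,g)}$ in \eqref{bordered} gives the rolls. \qed

\medskip
We shall also need the following fact. At the roll $b_{k_\flat,0}$,
\begin{equation}\label{nondeg}
(\dot b,\dot\varpi,\dot\omega)\mapsto\big(d\Phi(\dot b,\dot\varpi,\dot\omega),\ \Im\fa(\dot b)\big)\quad\text{is an isomorphism }\cX\times\R\to\cY\times\R .
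\end{equation}
Its index is zero, since the roll is close to the spiral. An element of its kernel is tangent to the family of solutions of \eqref{bordered}, with $\dot k=\dot g=\dot d=0$. This gives $s(F_c\dot c+2sF_m\dot s)=0$. Hence $\dot c=\dot s=0$, and the element vanishes. Note that the phase condition $\Im\fa(b)=0$ is linear and does not depend on $k$.

\section{Coupling with the interior}\label{sec:int}

From now on $\mu$, $a$ and $k_\flat$ are fixed. Constants may depend on them, but not on $\eta$ nor on the integer $n$ below. Recall that $1/\e=\mu/\eta$ and $\nu=\mu\eta$.

\subsection{The two-scale system}

We look for a solution of the form
\begin{equation}\label{ansatz}
G+\uint(t,x,z)+b\Big(t,x,\frac{\Theta(t,x)}\eta,\frac z\eta\Big),\qquad\p_x\Theta=k,\quad\p_t\Theta=-\omega .
\end{equation}
The field $\uint$ is $2$-periodic in $z$, with even horizontal part and odd vertical part. It therefore satisfies the boundary conditions at $z=1$. We measure it in the Banach algebra $\cW$ with norm
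\[
\Big\|\sum_{l\in\pi\Z}f_le^{ilz}\Big\|_\cW=\sum_{l\in\pi\Z}(1+\eta|l|)^4|f_l| .
\]
The map $f\mapsto f(\eta\,\cdot)$ is uniformly bounded from $\cW$ to $W^{4,\infty}(\R_+)$.

It is convenient to describe Ekman suction as an exchange of mass between $b$ and $\uint$. Fix an even function $\chi_0\in C_c^\infty(-1,1)$ with $\int_0^\infty\chi_0=1$. Let $\chi_\eta$ be the $2$-periodic function equal to $\chi_0(z/\eta)$ on $[-1,1]$. Its Fourier coefficients are $\eta\hat\chi(\eta l)$, where $\hat\chi$ is a Schwartz function and $\hat\chi(0)=1$. In particular $\chi_\eta$ is bounded in $\cW$.

In the interior we require
\begin{equation}\label{int}
\begin{gathered}
\Big(\p_t+G_1\p_x+\frac\mu\eta e_3\wedge{}-\mu\eta\Delta\Big)\uint+\nabla p=-\dv(\uint\otimes\uint)-\chi_\eta\,(\p_x\fm[b])\,\uint,\\
\dv\uint=-\chi_\eta\,\p_x\fm[b].
\end{gathered}
\end{equation}
The right-hand side of the first line is just $-\uint\cdot\nabla\uint$. For the layer, set
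\[
A=G+\uint(t,x,\eta\zeta),\qquad D_t=\eta\p_t-\omega\p_\theta,\qquad D=(\eta\p_x+k\p_\theta,\,0,\,\p_\zeta).
\]
We require
\begin{equation}\label{BL}
\begin{gathered}
D_tb+(A+b)\cdot Db+b\cdot DA+\mu e_3\wedge b-\mu D\cdot Db+D\varpi=0,\\
D\cdot b-\eta\chi_0(\zeta)\p_x\fm[b]=0,\qquad(b+A)_{|\zeta=0}=0,
\end{gathered}
\end{equation}
together with
\begin{equation}\label{phase}
\p_tk+\p_x\omega=0,\qquad\Im\fa(b)=0 .
\end{equation}
If \eqref{int}--\eqref{phase} hold, then \eqref{ansatz} solves the equations in \eqref{NSC} and vanishes at $z=0$. By the definition of $\fm$, the divergence expression in \eqref{BL} has zero integral whenever $(b,\varpi)$ takes values in $\cX$. So the left-hand sides of \eqref{BL} take values in $\cY$.

The unknown is $y=(b,\varpi,\omega,k,\uint)\in\cX\times\R^2\times\cW^3$, and the system is polynomial of degree three in $y$. Choose $k_\eta\in\eta\Z$ with $|k_\eta-k_\flat|\le\eta$. The roll with parameters $(k_\eta,0)$, together with $\uint=0$, is a solution $y^0$ independent of $(t,x)$.

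We linearize at $y^0$, complexify all spaces and real linear maps, and consider perturbations proportional to $e^{\Lambda t+i\xi x}$, where
\begin{equation}\label{sector}
\xi\in\Z,\qquad \Re\Lambda\gtrsim n,\qquad|\Lambda|+|\xi|\lesssim n,\qquad 1\le n\le1/\eta .
\end{equation}

\subsection{Response of the interior to Ekman suction}

\begin{lemma}\label{lem:int}
Assume \eqref{sector}. Let $\dot M\in\C$, and let $f$ have the parity of $\uint$. With $\p_x$ replaced by $i\xi$, the solution of
\[
\Big(\Lambda+i\xi G_1+\frac\mu\eta e_3\wedge{}-\mu\eta\Delta\Big)u+\nabla p=f,\qquad\dv u=-i\xi\dot M\chi_\eta
\]
is $u=\cR f+\dot g\,e_2+\dot M\tilde u$, where $\cR$ is linear and
\begin{equation}\label{intest}
|(\cR f)_l|\lesssim\frac{|f_l|}{n+|l|},\qquad \dot g=\mathbf 1_{\xi\ne0}\,\frac{\mu\dot M}{\Lambda+i\xi G_1},\qquad\|\tilde u\|_\cW\lesssim(\eta n)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
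Let $\kappa_l=(\xi^2+l^2)^{1/2}\neq0$. On divergence free vectors of frequency $(\xi,0,l)$, the projected Coriolis operator is skew-adjoint with eigenvalues $\pm il/\kappa_l$. The projected operator in the lemma is thus normal, and its eigenvalues have modulus
\[
\Big|\Lambda+i\xi G_1+\mu\eta\kappa_l^2\pm\frac{i\mu l}{\eta\kappa_l}\Big|\gtrsim n+\eta\kappa_l^2+\frac{|l|}{\eta\kappa_l}\ge n+2|l| .
\]
This gives the bound on $\cR$. For $\xi=l=0$ it follows from $\Re\Lambda\gtrsim n$.

Now let $f=0$, $\dot M=1$ and $\xi\ne0$. The mode $l=0$ is $\big(-\eta,\ \mu(\Lambda+i\xi G_1+\mu\eta\xi^2)^{-1},\ 0\big)=\dot ge_2+O(\eta)$. For $l\ne0$, the gradient part of $u_l$ has modulus $\eta|\xi||\hat\chi(\eta l)|/\kappa_l$. Its contribution to the norm is at most a constant times
\[
\eta|\xi|^{1/2}\sum_{l\ne0}|l|^{-1/2}(1+\eta|l|)^{-2}\lesssim(\eta n)^{1/2}.
\]
The divergence free part is driven by the Coriolis force on the gradient part, which has modulus $\mu|\hat\chi(\eta l)|\xi^2/\kappa_l^2$. We bound the eigenvalues below by a constant times $(n|l|/(\eta\kappa_l))^{1/2}$. The contribution of this part is then at most a constant times
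\[
\Big(\frac\eta n\Big)^{1/2}\xi^2\sum_{l\ne0}\kappa_l^{-3/2}|l|^{-1/2}\lesssim\Big(\frac\eta n\Big)^{1/2}|\xi|\lesssim(\eta n)^{1/2}.\qedhere
\]
\end{proof}

\subsection{The linearized problem}

Write $\Omega_k,\Omega_g,M_k,M_g$ for the derivatives at $(k_\flat,0)$. The dispersion relation of \eqref{limit} at this state is
\[
P(\lambda,\xi):=(\lambda+i\xi\Omega_k)(\lambda+i\xi G_1-\mu M_g)+i\xi\mu\,\Omega_gM_k=0,\qquad\xi\in\Z\setminus\{0\}.
\]
As $|\xi|\to\infty$, one root is
\[
\lambda=-i\xi\Omega_k-\frac{\mu\,\Omega_gM_k}{G_1-\Omega_k}+o(1).
\]
By \eqref{signs}, its real part has a positive limit. The real parts of the two roots add up to $\mu M_g$. Hence the supremum $\sigma_*$ of the real parts of all roots is positive and finite. We fix $\xi_0\ne0$ and $\lambda$ such that
\[
P(\lambda,\xi_0)=0,\qquad\Re\lambda>\tfrac34\sigma_* .
\]

\begin{proposition}\label{prop:lin}
There is $\vartheta\in(0,1)$ such that, for small $\eta$, the following holds.

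{\rm(i)} There is $\lambda_\eta\to\lambda$ such that the linearized system with $(\Lambda,\xi)=(\lambda_\eta,\xi_0)$ has a solution $\dot y$, bounded uniformly in $\eta$, with $\mu\fm[\dot b]=\lambda_\eta+i\xi_0G_1$.

{\rm(ii)} Let $j_1,j_2\ge0$ be integers with $2\le n:=j_1+j_2\le\vartheta/\eta$, and let
\[
\Lambda=j_1\lambda_\eta+j_2\bar\lambda_\eta,\qquad\xi=(j_1-j_2)\xi_0 .
\]
The linearized system with a source $f^{\rm BL}$ in \eqref{BL} and a source $f$ in the first line of \eqref{int} has a unique solution, and $\|\dot y\|\lesssim\|f^{\rm BL}\|_\cY+\|\cR f\|_\cW$.
\end{proposition}

\begin{proof}
Assume \eqref{sector} and $\eta n\le\vartheta$. In the linearization of \eqref{BL}, the terms containing $\eta\p_t$ or $\eta\p_x$ have norm $O(\eta n)$. Replacing $k_\eta$ by $k_\flat$ costs $O(\eta)$. Up to these errors the equation is
\[
d\Phi(\dot b,\dot\varpi,\dot\omega)+\dot k\,\p_k\Phi+\mathcal B\dot u^{\rm int}=f^{\rm BL},
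\]
where $\mathcal Bu=(u\cdot\nabla_kb+b_3\p_\zeta u,\ 0,\ u_{|\zeta=0})$, with $b$ the roll and $u$ evaluated at $z=\eta\zeta$. The operator $\mathcal B$ is uniformly bounded from $\cW^3$ to $\cY$, and $\mathcal Be_2=\p_g\Phi$.

Following Lemma \ref{lem:int}, we substitute $\dot u^{\rm int}=\cR f+\dot ge_2+\fm[\dot b]\tilde u$, and we first regard $(\dot k,\dot g)$ as given. If $\vartheta$ is small, \eqref{nondeg} and a Neumann series determine $(\dot b,\dot\varpi,\dot\omega)$ uniquely. It equals the derivative of the family of rolls in the direction $(\dot k,\dot g)$, up to an error
\[
O\big((\eta n)^{1/2}(|\dot k|+|\dot g|)+\|f^{\rm BL}\|_\cY+\|\cR f\|_\cW\big).
\]
Two conditions remain: $\Lambda\dot k+i\xi\dot\omega=0$, and the formula for $\dot g$ in \eqref{intest} with $\dot M=\fm[\dot b]$. They read
\begin{equation}\label{twobytwo}
\Big(Z(\Lambda,\xi)+O\big((\eta n)^{1/2}\big)\Big)\binom{\dot k}{\dot g}=O\big(\|f^{\rm BL}\|_\cY+\|\cR f\|_\cW\big),
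\end{equation}
where $Z(\Lambda,0)$ is the identity and, for $\xi\ne0$,
\[
Z=\begin{pmatrix}1+\dfrac{i\xi\Omega_k}\Lambda&\dfrac{i\xi\Omega_g}\Lambda\\[8pt]-\dfrac{\mu M_k}{\Lambda+i\xi G_1}&1-\dfrac{\mu M_g}{\Lambda+i\xi G_1}\end{pmatrix},\qquad
\det Z=\frac{P(\Lambda,\xi)}{\Lambda(\Lambda+i\xi G_1)} .
\]
The entries of $Z$ are bounded.

For $n=1$ and $\xi=\xi_0$, the matrix in \eqref{twobytwo} is holomorphic in $\Lambda$ near $\lambda$. By Rouch\'e's theorem, its determinant has a zero $\lambda_\eta\to\lambda$. Since $M_k\ne0$, a null vector satisfies $|\dot k|\lesssim|\dot g|$. We normalize it by $\dot g=1$, which proves (i).

In case (ii), we have $\Re\lambda_\eta\ge\frac23\sigma_*$ for small $\eta$. Thus \eqref{sector} holds, and $\Re\Lambda-\sigma_*\ge n\sigma_*/6$. If $\xi\ne0$, this gives $|P(\Lambda,\xi)|\ge(n\sigma_*/6)^2$. So $Z^{-1}$ is uniformly bounded, and \eqref{twobytwo} is uniformly solvable if $\vartheta$ is small.
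\end{proof}

\section{Proof of convergence}\label{sec:CV}

\subsection{An approximate solution with exponentially small error}

\emph{$\bullet$ First step. The expansion.} Let $N=\lfloor\vartheta/\eta\rfloor$. For a small $\rho>0$, independent of $\eta$, set
\[
w=\rho\,e^{\lambda_\eta t+i\xi_0x},\qquad y=y^0+\sum_{1\le j_1+j_2\le N}y_j\,w^{j_1}\bar w^{j_2}.
\]
We denote by $(\Lambda_j,\xi_j)$ the frequencies of the monomial of index $j=(j_1,j_2)$. The coefficient $y_{(1,0)}$ is the solution given by Proposition \ref{prop:lin}(i), and $y_{(0,1)}$ is its conjugate. The other coefficients are defined recursively by Proposition \ref{prop:lin}(ii), so that \eqref{int}--\eqref{phase} hold up to degree $N$ in $(w,\bar w)$. By uniqueness, $y$ is real.

Let $Y_n=\sum_{j_1+j_2=n}\|y_j\|$. In the nonlinear terms of \eqref{BL}, slow derivatives occur only through $\eta\p_x$, which is bounded on monomials of degree at most $N$. The products are bounded into $\cY$, by the algebra properties of the spaces $H^j_a$.

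In the terms of degree $n$ of \eqref{int}, a derivative $\p_x$ costs a factor $O(n)$, and the outer derivative $\p_z$ costs a factor $|l|$. Both are absorbed by $\cR$, according to \eqref{intest}. Hence
\[
Y_1\le C,\qquad Y_n\le C\sum_{n_1+n_2=n}Y_{n_1}Y_{n_2}+C\sum_{n_1+n_2+n_3=n}Y_{n_1}Y_{n_2}Y_{n_3}\qquad(2\le n\le N),
\]
where all $n_i\ge1$. By induction, $Y_n$ is at most the $n$-th Taylor coefficient of the analytic solution of $Y=Cs+C(Y^2+Y^3)$ which vanishes at $s=0$. Therefore
\begin{equation}\label{majorant}
Y_n\le C_1^n\qquad(1\le n\le N),
\end{equation}
with $C_1$ independent of $\eta$.

We choose $\rho$ so that $C_1|w|\le1/2$ for $0\le t\le1$. Then $y$ and each of its derivatives in $(t,x)$ are bounded uniformly in $\eta$. The linear equations of the system hold exactly. In the other ones, the residual consists of monomials of degrees between $N+1$ and $3N$. It is thus $O(\eta^{-C}2^{-N})$, and so is any fixed number of its derivatives in $(t,x)$.

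\smallskip
\emph{$\bullet$ Second step. Return to the physical variables.} Define
\[
\Theta=k_\eta x-\Omega(k_\eta,0)\,t-\sum_j\frac{\omega_j}{\Lambda_j}\,w^{j_1}\bar w^{j_2}.
\]
By \eqref{phase}, $\p_x\Theta=k$ and $\p_t\Theta=-\omega$. Since $k_\eta\in\eta\Z$, the function $\Theta/\eta$ is well defined modulo $2\pi$ on $\T$.

Let $\chi_1$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ near $z=1$. We multiply the layer term in \eqref{ansatz}, and its pressure, by $\chi_1(z)$. The resulting field $u^1$ is $C^3$ and satisfies all the boundary conditions. The cut-off creates errors $O(\eta^{-C}e^{-a/(2\eta)})$. By the Sobolev embedding, there is $c_1>0$ such that $u^1$ solves the momentum equation up to $O(e^{-c_1/\eta})$ in $L^\infty$, and such that $h:=\dv u^1$ is $O(e^{-c_1/\eta})$ in $C^2_{t,x,z}$.

\smallskip
\emph{$\bullet$ Third step. The divergence corrector.} The function $h_0=\int_0^1h\,dz$ has zero mean in $x$, because $u^1_3$ vanishes at $z=0$ and $z=1$. Set
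\[
\uapp=u^1+\Big(\chi_1'(z)\,\p_x^{-1}h_0,\ \ 0,\ \ (1-\chi_1(z))h_0-\int_0^zh\Big).
\]
This field is $C^2$ and divergence free, and it satisfies the boundary conditions. For some $c_2,C_2>0$, it solves \eqref{NSC} on $[0,1]$ with a remainder $\mathcal F$, where
\begin{equation}\label{final}
\|\mathcal F\|_{L^\infty}\lesssim e^{-c_2/\eta},\qquad\|\uapp\|_{L^\infty}\lesssim1,\qquad\|\nabla\uapp\|_{L^\infty}\le C_2/\eta .
\end{equation}

\subsection{Energy estimate}

Let $u^\e_0=\uapp(0)$, and let $u^\e$ be a Leray solution with this datum. We combine the energy inequality for $u^\e$ with the weak formulation tested against $\uapp$. The Coriolis force does no work and the viscous term has a good sign. Hence the difference $e=u^\e-\uapp$ satisfies
\[
\tfrac12\|e(t)\|_{L^2}^2\le\int_0^t\Big(\|\nabla\uapp\|_{L^\infty}\|e\|_{L^2}^2+\|\mathcal F\|_{L^2}\|e\|_{L^2}\Big)\,ds .
\]
By \eqref{final} and Gronwall's lemma, $\|e(t)\|_{L^2}\lesssim\exp\big((C_2t-c_2)/\eta\big)$. We set $T=\min(1,c_2/(2C_2))$. The layer term is $O(\eta^{1/2})$ in $L^2(\Upsilon)$, so
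\begin{equation}\label{close}
\sup_{0\le t\le T}\|u^\e(t)-G-\uint(t)\|_{L^2(\Upsilon)}\lesssim\eta^{1/2}.
\end{equation}

\subsection{Identification of the limit}

Define
\[
g_j=\mathbf 1_{\xi_j\ne0}\,\frac{\mu\,\fm[b_j]}{\Lambda_j+i\xi_jG_1},\qquad g^\eta=\sum_jg_j\,w^{j_1}\bar w^{j_2}.
\]
Then $g_{(1,0)}=1$, the function $g^\eta$ has zero mean, and we have exactly
\begin{equation}\label{prelimit}
\p_tk+\p_x\omega=0,\qquad\p_tg^\eta+G_1\p_xg^\eta=\mu\Big(\fm[b]-\frac1{2\pi}\int_\T\fm[b]\,dx\Big).
\end{equation}

We claim that $\|\uint_j-g_je_2\|_\cW\to0$ for each fixed $j$. By Lemma \ref{lem:int}, it suffices to show that the image under $\cR$ of the nonlinear source tends to zero. We argue by induction on the degree. The term $\dv(\uint\otimes\uint)$ only involves the products $\uint_1\uint$ and $\uint_3\uint$, whose coefficients tend to zero in $\cW$. Up to $o(1)$ in $\cW$, the other term is a bounded multiple of $\chi_\eta e_2$, and
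\[
\|\cR(\chi_\eta e_2)\|_\cW\lesssim\sum_l\frac{\eta}{(1+|l|)(1+\eta|l|)^2}\longrightarrow0 .
\]
This proves the claim. By \eqref{majorant} and dominated convergence,
\begin{equation}\label{columnar}
\sup_{t,x}\|\uint-g^\eta e_2\|_\cW\longrightarrow0 .
\end{equation}

In \eqref{BL}, the terms with slow derivatives are $O(\eta)$. Together with \eqref{columnar}, this shows that $\Phi(b,\varpi,\omega;k,g^\eta)\to0$ in $\cY$, uniformly in $(t,x)$. Moreover $\Im\fa(b)=0$, and all the arguments are within $O(\rho+\eta)$ of the roll with parameters $(k_\flat,0)$. If $\rho$ is small, \eqref{nondeg} and the inverse function theorem give, uniformly,
\begin{equation}\label{slaved}
\omega-\Omega(k,g^\eta)\to0,\qquad\fm[b]-M(k,g^\eta)\to0 .
\end{equation}

By \eqref{majorant}, every sequence $\eta\to0$ has a subsequence along which all the coefficients $(k_j,g_j)$ converge. The functions $(k,g^\eta)$ then converge, with all their derivatives, to a power series $(k,g)$ in $w_0=\rho e^{\lambda t+i\xi_0x}$ and $\bar w_0$. By \eqref{prelimit} and \eqref{slaved}, the limit solves \eqref{limit}.

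This limit does not depend on the subsequence. Indeed, $w_0$ ranges over an annulus, so \eqref{limit} holds coefficient by coefficient. The constant term is $(k_\flat,0)$. We have $g_{(1,0)}=1$, which determines $k_{(1,0)}$ because $M_k\ne0$. The higher coefficients are then determined recursively, because the matrices $Z$ are invertible in degrees $n\ge2$. Hence the whole family converges. With \eqref{final}, \eqref{close} and \eqref{columnar}, this proves the first two assertions of Theorem \ref{thm:main}.

Finally, $g=2\Re w_0+O(\rho^2)$ and $\p_tg=2\Re(\lambda w_0)+O(\rho^2)$. Therefore
\[
\frac{d}{dt}\|g\|_{L^2(\T)}^2=\big(2\Re\lambda+O(\rho)\big)\|g\|^2_{L^2(\T)} .
\]
For small $\rho$ we have $g(0)\not\equiv0$, and the third assertion holds with $\sigma=\Re\lambda/2$. Since $g(0)=O(\rho)$ in every $C^j$ norm, the proof of Theorem \ref{thm:main} is complete. \qed

\section*{Appendix: proof of Lemma \ref{lem:airy}}

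(a) Let $q=\cA^{-1}f$, and set $I_1=\|(U-c)q\|$, $I_2=\delta\|q\|$, $I_3=\delta^2\|q\|_\kappa$. Taking the imaginary part of $\pr{\cA q,\bar q}$ and the real part of $\pr{\cA q,(U-c)\bar q}$, we get
\[
I_3^2\le\|f\|I_2,\qquad I_1^2\le\|f\|I_1+I_2I_3 .
\]
We split $\int|q|^2$ at $|\zeta-\zeta_c|=\delta$ and use $\|q\|_\infty^2\le2\|q\|\|q'\|$. This gives $I_2^2\lesssim I_1^2+I_2I_3$. Thus $I_2^2\lesssim\|f\|^2+\|f\|^{1/2}I_2^{3/2}$, and $I_1+I_2+I_3\lesssim\|f\|$. This is the first estimate. The second one follows by transposition, and the last one from $\|f/\varrho\|\lesssim\delta^{-1/2}\|f\|_\infty+\|f\|$.

\smallskip
(b) For real $Y$, consider the Scorer-type function
\[
S(Y)=i\int_0^\infty e^{-iYt-t^3/3}\,dt .
\]
Integrations by parts give $YS+iS''=1$, and $S=1/Y+O(Y^{-4})$, $S'=O(Y^{-2})$ at infinity. The real part of $S$ is odd. Fourier inversion gives $\int_\R\Im S=\pi$. Plancherel's formula gives $\int_\R S^2=0$, since the Fourier transform of $S$ is supported in a half-line.

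Fix a real $\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $\zeta_0$, and set
\[
\Sigma(\zeta)=\frac{\chi(\zeta)}{U'(\zeta_c)\,\delta_c}\,S\Big(\frac{\zeta-\zeta_c}{\delta_c}\Big),\qquad\delta_c=\delta\,U'(\zeta_c)^{-1/3}.
\]
The properties of $S$ give $|\Sigma|\lesssim1/\varrho$, $|\Im\Sigma|\lesssim\delta^3/\varrho^4$, $\int\Sigma=O(1)$ and $\int\Sigma^2=O(1)$. They also give
\[
B=\frac{\pi}{U'(\zeta_c)}\mathbf 1_{\zeta>\zeta_c}+O\Big(\frac\delta\varrho\Big),\qquad
\int_{\zeta_c}^\infty\Sigma=\frac{\log(1/\delta)}{U'(\zeta_c)}+O(1).
\]
This proves \eqref{Sigma}.

Next,
\[
\cA\Sigma-\chi=\big(U-c-U'(\zeta_c)(\zeta-\zeta_c)-i\delta^3\kappa^2\big)\Sigma+O(\delta^3)=O(\varrho),
\]
and this function is supported in a fixed compact set. Let $\|f\|_{H^1}\le1$. Hardy's inequality yields $\|(f-f(\zeta_c)\cA\Sigma)/\varrho\|\lesssim1$. By (a), this is the first estimate in \eqref{LAP}. The second one follows from the first, from $\int\Sigma=O(1)$, and from $|h-h(\zeta_c)|\le|\zeta-\zeta_c|^{1/2}$. The third one follows from the second and from the identity $\delta^3\|\cA^{-1}f\|_\kappa^2=|\Im\pr{\cA^{-1}f,\bar f}|$.

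Finally, let $f$ be real. Then $\Im\cA^{-1}f=f(\zeta_c)\Im\Sigma+R$, with $R$ bounded in $L^2$. The measures $\Im\Sigma\,d\zeta$ converge weakly to $\pi/U'(\zeta_0)$ times the Dirac mass at $\zeta_0$. Moreover
\[
(U-c)\Im\cA^{-1}f=-\delta^3\Re\Delta_\kappa\cA^{-1}f\longrightarrow0\quad\text{in }H^{-1}.
\]
Every weak limit $R_0\in L^2$ of $R$ thus satisfies $(U-c_0)R_0=0$, and so it vanishes. This proves \eqref{Plemelj}. \qed

\end{document}
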